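\documentclass{amsart}
\usepackage{amsmath,amssymb,amsthm}
\allowdisplaybreaks
\theoremstyle{plain}
\newtheorem*{conjecture}{Conjecture}
\newtheorem{theorem}{Theorem}
\newtheorem{proposition}{Proposition}
\newtheorem{lemma}{Lemma}
\newtheorem{corollary}{Corollary}
\newtheorem{Definition}{Definition}
\newtheorem{Remark}{Remark}
\numberwithin{equation}{section}
\newcommand{\A}{\mathbb A}
\newcommand{\cS}{\mathcal S}
\newcommand{\cT}{\mathcal T}
\newcommand{\cD}{\mathcal D}
\newcommand{\cN}{\mathcal N}
\newcommand{\Sp}{\mathrm{Sp}}
\newcommand{\SL}{\mathrm{SL}}
\newcommand{\Mp}{\widetilde{\mathrm{Sp}}}

\title[Triple products of theta lifts]
{Triple products of theta lifts to orthogonal groups
and quantum unique ergodicity with a power saving}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let $V$ be an anisotropic quadratic space of dimension at least $13$ over a
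number field. We prove that the $L^2$-mass of a Hecke eigenfunction on
$\mathrm O(V)$ which is a theta lift from $\SL_2$, or from its double cover,
becomes equidistributed with a power saving. The estimate is unconditional. It
allows every signature and every archimedean type, and it is uniform in the
eigenvalue, the weight and the level. In particular, the conjecture of Rudnick
and Sarnak holds with a polynomial rate for theta lifts on compact arithmetic
hyperbolic manifolds of dimension at least $12$. So does its holomorphic
analogue on compact orthogonal Shimura varieties of dimension at least $11$.
The role of Watson's formula is taken by an identity which expresses the triple
product of three lifts through their orthogonal periods.
\end{abstract}

\maketitle

\section{Introduction}

A basic question about an automorphic form is how its mass is distributed.
Rudnick and Sarnak~\cite{RS} conjectured that the mass of Laplace eigenfunctions
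on a compact negatively curved manifold becomes uniform as the eigenvalue grows.
This property is called quantum unique ergodicity.

For Hecke eigenforms on arithmetic surfaces, the formula of Watson~\cite{Wa}
turns this into a question about central $L$-values, and a polynomial rate of
convergence amounts to a subconvex bound. Equidistribution was proved by
Lindenstrauss~\cite{Li} for Maass forms, by Holowinsky and
Soundararajan~\cite{HS} for holomorphic forms, and by Nelson, Pitale and
Saha~\cite{NPS} in the level aspect. A logarithmic rate for Maass forms was
obtained recently; see Zenz~\cite{Ze}. A polynomial rate is known for dihedral
forms, by Sarnak~\cite{Sa} and by Liu and Ye~\cite{LY}.

On larger groups, Watson's formula has descendants in the refined Gross--Prasad
formulas, such as the one for special Bessel periods proved by Furusawa and
Morimoto~\cite{FM}. The triple product is no longer among the periods which
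these formulas govern, and much less is known about mass. The ergodic method has
been extended by Silberman and Venkatesh~\cite{SV} and by Shem-Tov and
Silberman~\cite{SS}. The works closest to this paper concern lifts.
J\"a\"asaari, Lester and Saha~\cite{JLS} proved the conjecture of Cogdell and
Luo~\cite{CL} for Saito--Kurokawa lifts under the generalized Riemann
hypothesis, and de Faveri and Shem-Tov~\cite{dFS} proved equidistribution for
lifts on hyperbolic $4$-manifolds.

In this paper we prove equidistribution with a polynomial rate for the theta
lifts from $\SL_2$ to all anisotropic orthogonal groups in at least $13$
variables. These are the higher dimensional analogues of the eigenfunctions with
abnormally large values found in \cite{RS}. As in \cite{FM}, the tools are the
Rallis inner product formula and the period which is the pull-back of a
Whittaker period under the theta correspondence. We apply them to a product of
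three lifts. No estimate for an $L$-function is needed.

\subsection{Notation}
Let $F$ be a number field, $\A=F_\infty\times\A_f$ its ring of adeles and $\psi$
a non-trivial character of $\A/F$. Absolute values are normalized so that the
product formula holds. At a finite place $v$ we write $\mathcal O_v$, $\varpi_v$
and $N_v$ for the ring of integers, a prime element and the order of the residue
field. For an algebraic group $\mathbf G$ we put
$[\mathbf G]=\mathbf G(F)\backslash\mathbf G(\A)$.

Let $(V,q)$ be an \emph{anisotropic} quadratic space over $F$ of dimension
\[
m\ge 13.
\]
Put $(x,y)=q(x+y)-q(x)-q(y)$ and $G=\mathrm O(V)$. The space $[G]$ is compact.
We give it the invariant probability measure, and we do the same for the
orthogonal group of any subspace of $V$. A function on $[G]$ is called smooth if
it is $C^\infty$ under $G(F_\infty)$ and is fixed by an open subgroup of
$G(\A_f)$.

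Fix a basis of $V$. It determines a lattice $L_v$ at each finite place and a
maximum norm $\|\cdot\|_v$ at every place. Let $K_v$ be the stabilizer of $L_v$
in $G(F_v)$, and let $K_v(j)$ be its principal congruence subgroup of level
$\varpi_v^j$. Fix a finite set $S$ of places, containing the archimedean and the
dyadic ones. We take $S$ so large that the ring of $S$-integers is principal,
and that $\psi_v$ is unramified and $L_v$ is self-dual for all $v\notin S$.
Implied constants may depend on all the data fixed in this introduction.

\subsection{Theta lifts and orthogonal periods}
For a Schwartz--Bruhat function $\varphi\in\cS(V(\A)^r)$ we put
\[
\theta_\varphi(g)=\sum_{x\in V^r}\varphi(g^{-1}x),\qquad
\theta^0_\varphi=\theta_\varphi-\int_{[G]}\theta_\varphi .
\]
Let $\cT_r\subset L^2([G])$ be the closure of the space of these
$\theta_\varphi$. It is stable under $G(\A)$ and under complex conjugation. It
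is not orthogonal to the constants, and therefore contains them.

\begin{Definition}
The space of theta lifts is the orthogonal complement $\cT$ of the constants in
$\cT_1$, i.e. the closure of
$\{\theta^0_\varphi:\varphi\in\cS(V(\A))\}$.
\end{Definition}

Let
\[
\Omega=\{y\in V(\A):q(y)\in F^\times\}=\coprod_{d\in F^\times}\Omega_d,
\qquad \Omega_d=\{y\in V(\A):q(y)=d\}.
\]
By the theorems of Hasse--Minkowski and Witt, every $y\in\Omega$ has the form
$g^{-1}x$ with $g\in G(\A)$ and $0\ne x\in V$. We give each $\Omega_d$ the
Tamagawa measure attached to the form $dy/dq$. The resulting measure on $\Omega$
is invariant under $G(\A)$ and $F^\times$. The height
$\|y\|=\prod_v\|y_v\|_v$ is a function on $F^\times\backslash\Omega$. The
product formula for $q(y)$ shows that $\|y\|\gg1$.

\begin{Definition}
For a smooth function $f$ on $[G]$, its orthogonal period is the function
$f^\natural$ on $F^\times\backslash\Omega$ given by
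\[
f^\natural(g^{-1}x)=\int_{[\mathrm O(x^\perp)]}f(hg)\,dh
\qquad(g\in G(\A),\ 0\neq x\in V).
\]
\end{Definition}

This is well defined by Witt's theorem, and the map $f\mapsto f^\natural$
commutes with $G(\A)$.

\subsection{The equidistribution conjecture in our case}
\subsubsection{Hecke operators}
Let $v\notin S$. A neighbor of $L_v$ is a self-dual lattice $L'$ such that
$L_v/(L_v\cap L')$ has length one. Write the neighbors as $g_iL_v$ with
$g_i\in G(F_v)$. For a right $K_v$-invariant function $f$ put
$T_vf(g)=\sum_if(gg_i)$. Given a finite set $\Sigma$ of places, we call $f$ a
\emph{Hecke eigenfunction outside $\Sigma$} if it is $K_v$-invariant and an
eigenfunction of $T_v$ for every $v\notin S\cup\Sigma$.

\subsubsection{Frequency}
We measure oscillation at all places at once, in the manner of Michel and
Venkatesh~\cite{MV}. Fix a basis $\{X_i\}$ of the real Lie algebra of
$G(F_\infty)$ and put $\Delta=1-\sum_iX_i^2$. At a finite place, let $\cN_v$ act
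as $1$ on the $K_v$-fixed vectors. For $j\ge1$, let it act as $N_v^j$ on the
$K_v(j)$-fixed vectors whose average over $K_v(j-1)$ is zero. Put
\[
\cN=\prod_{v<\infty}\cN_v,\qquad \cD=\Delta\cN .
\]
These operators act on every smooth representation of $G(\A)$. On $L^2([G])$ we
have $\Delta\ge1$ and $\cN\ge1$. The inverse $\cD^{-1}$ preserves $\cT$, and it
preserves smoothness because $\Delta$ is elliptic. For a unit vector $f$, the
number $\|\cD^{-1}f\|$ is small when $f$ has a large Laplace eigenvalue or a
large weight, or when $f$ is orthogonal to all vectors of small level.

The arithmetic case of the conjecture of \cite{RS} and its holomorphic analogue
read as follows.

\begin{conjecture}
Let $f$ run through $L^2$-normalized Hecke eigenforms of a fixed level on a
connected locally symmetric space attached to $G$. Suppose that they are Maass
forms of growing eigenvalue, or holomorphic forms of growing weight. Then the
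measures with density $|f|^2$ converge weakly to the uniform probability
measure.
\end{conjecture}

\subsection{Main Theorem}

\begin{theorem}\label{t:main}
Let $V$ be anisotropic of dimension $m\ge13$.
\begin{enumerate}
\item Let $f_1,f_2\in\cT$ be smooth, and let $f_3=\theta^0_\varphi$ with
$\varphi\in\cS(V(\A))$. Then
\begin{equation}\label{e:triple}
\int_{[G]}f_1f_2f_3\,dg=
\int_{F^\times\backslash\Omega}f_1^\natural f_2^\natural f_3^\natural\,dy,
\end{equation}
and the right hand side converges absolutely.
\item For every automorphic form $\Psi$ on $[G]$ there is a constant $C_\Psi$
with the following property. If $f\in\cT$ is a smooth Hecke eigenfunction
outside a finite set $\Sigma$ and $\|f\|=1$, then
\begin{equation}\label{e:main}
\left|\int_{[G]}|f|^2\,\Psi\,dg-\int_{[G]}\Psi\,dg\right|
\le C_\Psi\,(1+|\Sigma|)^4\,\|\cD^{-1}f\|^{1/15}.
\end{equation}
\end{enumerate}
\end{theorem}

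\begin{Remark}
The constant $C_\Psi$ does not depend on the level of $f$. At the archimedean
places $f$ is arbitrary: it need not be finite under a maximal compact subgroup,
nor satisfy a differential equation. Thus the theorem also covers discrete
series, for which there is no invariant flow to exploit.
\end{Remark}

\begin{Remark}
The identity \eqref{e:triple} comes from the orbit decomposition behind the
triple product integral of Garrett~\cite{Ga} and of Piatetski-Shapiro and
Rallis~\cite{PR}. The idea of combining that integral with the Siegel--Weil
formula appears in Harris and Kudla~\cite{HK}. Here the unfolded integral is
read on the orthogonal group, where it can be estimated uniformly in $f_1$ and
$f_2$.
\end{Remark}

\begin{Remark}
We do not prove the full Conjecture. Theorem~\ref{t:main} says nothing about
eigenforms orthogonal to $\cT$, which are the great majority. It does not cover
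$m\le12$ or isotropic $V$, and so it does not contain the results of \cite{JLS}
or \cite{dFS}. We do not expect the exponent $1/15$ to be optimal.
\end{Remark}

The next statement is deduced in Section~\ref{s:cor}.

\begin{corollary}\label{c:main}
Let $f_j\in\cT$ be smooth unit vectors which are Hecke eigenfunctions outside a
fixed finite set. Suppose that $f_j\to0$ weakly, as happens when the $f_j$ are
mutually orthogonal. Then $|f_j|^2dg\to dg$ weakly on $[G]$.
\end{corollary}

Let us outline the proof of \eqref{e:main}. A product of two theta series of
genus one is a theta series of genus two. So only three kinds of $\Psi$ matter:
constants, lifts of cusp forms of genus one, and lifts of cusp forms of genus
two.

For the third kind, the Rallis inner product formula shows that multiplication
by $\Psi$, followed by projection to $\cT$, is a smoothing operator on $\cT$.
For the second kind we use \eqref{e:triple}. Since $\Psi^\natural$ decays with
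the height, it is enough to show that
\begin{equation}\label{e:M}
M_f(T)=\int_{y\in F^\times\backslash\Omega,\ \|y\|\le T}|f^\natural(y)|^2\,dy
\end{equation}
is small when $T$ is small. We prove a Bessel inequality which shows that
$M_f(T)$ grows at most logarithmically until $T$ reaches a fixed power of the
frequency of $f$. On the other hand, the Hecke relations force $M_f(T)$ to grow
like a power of $T$. Hence its initial values are small.

\subsection{The conjecture of Rudnick and Sarnak}
Suppose that $F\ne\mathbb Q$ is totally real, that $V$ has signature $(n,s)$ at
one real place, and that $V$ is definite at the others. Let $K_\infty$ be a
maximal compact subgroup of $G(F_\infty)$, let $K$ be an open compact subgroup
of $G(\A_f)$, and put $X=[G]/K_\infty K$. For $s=1$ this is a finite union of
compact hyperbolic orbifolds of dimension $n$, which are manifolds when $K$ is
small. For $s=2$ the symmetric space is Hermitian of complex dimension $n$.

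\begin{theorem}\label{t:RS}
Fix $K$ and $\Sigma$. Let $f\in\cT$ be a $K$-invariant Hecke eigenfunction
outside $\Sigma$ with $\|f\|=1$, and let $\Psi$ be a Laplace eigenfunction on
$X$.
\begin{enumerate}
\item If $s=1$, $n\ge12$ and $f$ is a Laplace eigenfunction on $X$ with
eigenvalue $\lambda>0$, then
\[
\int_X|f|^2\Psi=\int_X\Psi+O_\Psi\bigl(\lambda^{-1/15}\bigr).
\]
The same holds for any $s\ge1$ with $n+s\ge13$.
\item If $s=2$, $n\ge11$ and $f$ corresponds to a holomorphic form of weight
$\kappa>0$, then
\[
\int_{[G]}|f|^2\Psi=\int_{[G]}\Psi+O_\Psi\bigl(\kappa^{-2/15}\bigr).
\]
\end{enumerate}
\end{theorem}

\begin{proof}
Take the $X_i$ adapted to the Cartan decomposition, and orthonormal for a
$K_\infty$-invariant inner product which induces the metric of $X$. We have
$\|\cD^{-1}f\|\le\|\Delta^{-1}f\|$. In case (1), $\Delta f=(1+\lambda)f$. In
case (2), let $X_1$ span the Lie algebra of $\mathrm{SO}(2)\subset K_\infty$.
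Then $X_1^2f=-c\kappa^2f$ with a constant $c>0$. Since $\Delta$ commutes with
$X_1$ and $\Delta\ge1-X_1^2$, we get $\|\Delta^{-1}f\|\ll\kappa^{-2}$. Both
assertions now follow from \eqref{e:main}.
\end{proof}

\begin{Remark}
For $s=1$ there are infinitely many $f$ as in (1). Indeed, choose $x\in V$ with
$x^\perp$ totally definite. The functional $f\mapsto f^\natural(x)$ is a finite
positive combination of point masses on $X$, and it vanishes on $\cT_1^\perp$ by
\eqref{e:unfold} below. It is not given by a smooth function, so infinitely many
Laplace eigenspaces meet $\cT$. The Hecke operators can be diagonalized on each
intersection.
\end{Remark}

\subsection{Organization of the paper}
In Section~\ref{s:reduction} we derive from the Siegel--Weil formula the
identities which we need, and we reduce Theorem~\ref{t:main} to two estimates,
Propositions~\ref{p:two} and~\ref{p:period}. These are proved in
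Section~\ref{s:estimates}. Corollary~\ref{c:main} is proved in
Section~\ref{s:cor}.

\section{Reduction to two estimates}\label{s:reduction}

\subsection{Set up}
Let $W_r$ be the symplectic space of dimension $2r$, let $\Sp_r$ be its isometry
group, and let $P_r$ be the Siegel parabolic subgroup. Let $\omega$ be the Weil
representation of the metaplectic group $\Mp_r(\A)$ on $\cS(V(\A)^r)$. It
commutes with $G(\A)$, and $\theta_{\omega(\gamma)\varphi}=\theta_\varphi$ for
$\gamma\in\Sp_r(F)$. We write $[\varphi,\varphi']=\int\varphi\varphi'$, the
measure being the self-dual one.

Put $\Gamma=\SL_2(F)$, and let $A$ and $U$ be its diagonal and upper unipotent
subgroups. For $r=1$, the element
$\left(\begin{smallmatrix}1&b\\0&1\end{smallmatrix}\right)$ acts by
multiplication by $\psi(bq(y))$, and the Weyl element acts by the Fourier
transform. The element $\mathrm{diag}(a,a^{-1})$ sends $\varphi$ to
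$|a|^{m/2}\varphi(ay)$, up to a factor of modulus one which is trivial for
$a\in F^\times$.

The Siegel--Weil formula, in the range treated by Weil~\cite{We}, states that
\begin{equation}\label{e:SW}
\int_{[G]}\theta_\varphi\,dg=
\sum_{\gamma\in P_r(F)\backslash\Sp_r(F)}\omega(\gamma)\varphi(0)
\qquad(m>2r+2).
\end{equation}
We use it for $r\le4$. The terms are indexed by the rational Lagrangian
subspaces of $W_r$. The sum of their absolute values is bounded by a continuous
seminorm of $\varphi$. When $\varphi$ is replaced by $\omega(s)\varphi$, it is
bounded by a convergent Eisenstein series, which has moderate growth in $s$. For
$r=1$ the formula takes the form
\begin{equation}\label{e:SW1}
\int_{[G]}\sum_{0\ne x\in V}\varphi(g^{-1}x)\,dg
=\sum_{b\in F}\int_{V(\A)}\varphi(y)\psi(bq(y))\,dy
=\int_\Omega\varphi(y)\,dy ;
\end{equation}
see again \cite{We}. We note two consequences. Unfolding the left hand side
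along the orbits of $G(F)$ gives
\begin{equation}\label{e:unfold}
\int_{[G]}\bigl(\theta_\varphi-\varphi(0)\bigr)f\,dg
=\int_\Omega\varphi\,f^\natural\,dy
\end{equation}
for smooth $f$. Also, since $[G]$ is compact and $V$ contains $O(T^m)$ rational
lines of height at most $T$, we have
\begin{equation}\label{e:vol}
\operatorname{vol}\{y\in F^\times\backslash\Omega:\|y\|\le T\}\ll T^m .
\end{equation}

\begin{lemma}\label{l:count}
Let $n\ge1$ and $\sigma>n+1$. For ideles $\tau$ with $|\tau|\gg1$ we have
\[
\sum_{w\in F^n}\prod_v\max\bigl(1,\|w/\tau_v\|_v\bigr)^{-\sigma}\ll|\tau|^n .
\]
\end{lemma}

\begin{proof}
Multiply $\tau$ by an element of $F^\times$ so that its finite part lies in a
fixed compact set and its archimedean components are all $\gg1$. The summand,
viewed as a function on $\A^n$, then changes by a bounded factor under
translation by a fixed relatively compact fundamental domain for $F^n$. So the
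sum is majorized by the integral over $\A^n$. This integral is $|\tau|^n$ times
a product whose factor at a finite place is $1+O(N_v^{n-\sigma})$, and the
product converges.
\end{proof}

\subsection{Rallis inner product formula}
For a cusp form $\Xi$ on $\Mp_r(\A)$, genuine exactly when $m$ is odd, put
\[
\theta(\Xi,\varphi)=\int_{[\Sp_r]}\Xi(s)\,\theta_{\omega(s)\varphi}\,ds .
\]
We need the computation of Rallis~\cite{Ra2} in the following form.

\begin{lemma}\label{l:rallis}
\begin{enumerate}
\item For $\varphi_1,\varphi_2\in\cS(V(\A))$,
\begin{equation}\label{e:rallis1}
\int_{[G]}\theta^0_{\varphi_1}\theta^0_{\varphi_2}\,dg
=\sum_{\gamma\in\Gamma}[\omega(\gamma)\varphi_1,\varphi_2].
\end{equation}
\item Let $\Psi=\theta(\Xi,\varphi_0)$ with $r=2$. Then $\Psi$ is orthogonal to
$\cT_1$, and for $\Phi\in\cS(V(\A)^2)$,
\begin{equation}\label{e:rallis2}
\int_{[G]}\Psi\,\theta_\Phi\,dg
=\int_{\Sp_2(\A)}\Xi(s)\,[\omega(s)\varphi_0,\Phi]\,ds .
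\end{equation}
\end{enumerate}
The right hand sides converge absolutely.
\end{lemma}

\begin{proof}
The Lagrangians of $W_r\oplus W_r$ which meet the first summand trivially are
graphs. They are permuted simply transitively by $\Sp_r(F)\times1$, and one of
them contributes the functional $[\ ,\ ]$ to \eqref{e:SW}.

For $r=1$, the remaining Lagrangians are the sums of a line in each summand. They
contribute $\int\theta_{\varphi_1}\cdot\int\theta_{\varphi_2}$. This proves (1).

For (2), apply \eqref{e:SW} to $W_2\oplus W_{r'}$ with $r'=1,2$, and integrate
against $\Xi$. Suppose that a Lagrangian meets the first summand in $Z\ne0$. The
unipotent radical of the stabilizer of $Z$ in $\Sp_2$ preserves this Lagrangian,
and its adelic points fix the corresponding functional. So the
$\Sp_2(F)$-orbit of the Lagrangian contributes zero, because $\Xi$ is cuspidal.
For $r'=1$ every Lagrangian is of this type. For $r'=2$ only the graphs remain,
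and they unfold to \eqref{e:rallis2}.
\end{proof}

\subsection{Orthogonal periods of theta series}

\begin{lemma}\label{l:period}
For $\varphi\in\cS(V(\A))$ and $y\in\Omega$ we have
\begin{equation}\label{e:period}
(\theta^0_\varphi)^\natural(y)
=\sum_{\gamma\in U\backslash\Gamma}\omega(\gamma)\varphi(y)
=\sum_{c\in F^\times}\varphi(cy)
+\sum_{c\in F^\times}\int_\Omega\varphi(z)\,\psi\bigl(c(y,z)\bigr)\,dz,
\end{equation}
and
\begin{equation}\label{e:decay}
\sum_{\gamma\in U\backslash\Gamma}|\omega(\gamma)\varphi(y)|
\ll_\varphi\|y\|^{2-m/2}.
\end{equation}
\end{lemma}

\begin{proof}
We begin with \eqref{e:decay}. The cosets $U\gamma$ correspond to the bottom rows
$w\in F^2\setminus\{0\}$. The Iwasawa decomposition of $\gamma$ in $\SL_2(\A)$
has diagonal part $\mathrm{diag}(a,a^{-1})$, where $|a_v|_v=\|w\|_v^{-1}$ at the
finite places and $|a_v|_v\asymp\|w\|_v^{-1}$ at the infinite ones. The
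translates of $\varphi$ by the maximal compact subgroup are uniformly
$O(\prod_v\max(1,\|\cdot\|_v)^{-m/2})$. Hence
\[
|\omega(\gamma)\varphi(y)|\ll\prod_v\max\bigl(\|w\|_v,\|y_v\|_v\bigr)^{-m/2}.
\]
Now apply Lemma~\ref{l:count} with $n=2$ and $|\tau_v|_v=\|y_v\|_v$.

To prove \eqref{e:period} we may assume, by equivariance, that $y=x\in V$. Write
$V=Fx\oplus x^\perp$ and apply \eqref{e:SW} to $x^\perp$. Summation over the line
$Fx$ is a $\Gamma$-invariant functional, so we get
\[
\int_{[\mathrm O(x^\perp)]}\theta_\varphi(h)\,dh
=\sum_{\gamma\in AU\backslash\Gamma}\ \sum_{c\in F}\omega(\gamma)\varphi(cx).
\]
The terms with $c=0$ add up to $\int_{[G]}\theta_\varphi$. The others give the
sum over $U\backslash\Gamma$. The second equality in \eqref{e:period} follows
from the Bruhat decomposition and from \eqref{e:SW1}, applied to the function
$z\mapsto\varphi(z)\psi(c(y,z))$.
\end{proof}

\subsection{Triple products of theta series}

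\begin{lemma}\label{l:triple}
The identity \eqref{e:triple} holds when $f_i=\theta^0_{\varphi_i}$ with
$\varphi_i\in\cS(V(\A))$ for $i=1,2,3$.
\end{lemma}

\begin{proof}
Apply \eqref{e:SW} to $W_1\oplus W_1\oplus W_1$. A Lagrangian which meets the
$i$-th summand non-trivially is the sum of a line in that summand and a
Lagrangian of the other two. So the Lagrangians which meet the $i$-th summand for
every $i$ in a subset $J\subset\{1,2,3\}$ contribute
\[
\prod_{i\in J}\int_{[G]}\theta_{\varphi_i}\cdot
\int_{[G]}\prod_{i\notin J}\theta_{\varphi_i}.
\]
By inclusion and exclusion, $\int f_1f_2f_3$ is the contribution of the
Lagrangians which meet none of the summands.

These form a single $\Gamma^3$-orbit (see \cite{Ga}, \cite{PR}). One of them
gives the functional $\Phi\mapsto\int_{V(\A)}\Phi(y,y,y)\,dy$. Its stabilizer is
$AU_0$, where $A$ is embedded diagonally and $U_0\subset U^3\simeq F^3$ is
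defined by $b_1+b_2+b_3=0$. We first sum over $U_0\backslash U^3\simeq F$ and use
\eqref{e:SW1}. This gives
\begin{align*}
\int_{[G]}f_1f_2f_3\,dg
&=\sum_{(\gamma_i)\in AU^3\backslash\Gamma^3}
\int_\Omega\prod_{i=1}^3\omega(\gamma_i)\varphi_i(y)\,dy\\
&=\int_{F^\times\backslash\Omega}\prod_{i=1}^3
\Bigl(\sum_{\gamma\in U\backslash\Gamma}\omega(\gamma)\varphi_i(y)\Bigr)\,dy .
\end{align*}
The rearrangement is justified by \eqref{e:decay} and \eqref{e:vol}, since
$3(m/2-2)>m$. We conclude by \eqref{e:period}.
\end{proof}

\subsection{Decomposition of the test function}

\begin{lemma}\label{l:decomp}
Every automorphic form on $[G]$ is a finite sum of functions of the following
kinds:
\begin{enumerate}
\item[(a)] constants;
\item[(b)] $\theta^0_\varphi$ with $\varphi\in\cS(V(\A))$;
\item[(c)] $\theta(\Xi,\varphi_0)$ with $\Xi$ a cusp form on $\Mp_2(\A)$;
\item[(d)] automorphic forms orthogonal to $\cT_2$.
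\end{enumerate}
\end{lemma}

\begin{proof}
Let $E$ be the span of the constants and of the lifts $\theta(\Xi,\varphi)$ for
$r=1,2$. Here $\Xi$ runs over cusp forms, and $\varphi$ runs over the dense
subspace of vectors whose archimedean component lies in the polynomial Fock
space. For such $\varphi$, the theta lift in either direction takes cusp forms
to automorphic forms. So $E$ is a submodule of the space of automorphic forms on
the compact quotient $[G]$, and that space equals $E\oplus E^\perp$.

Let $\Psi\in E^\perp$, and consider
$u(s)=\int_{[G]}\theta_{\omega(s)\varphi}\overline\Psi\,dg$. By the tower property
of Rallis~\cite{Ra1}, $u$ is cuspidal if the lifts of $\overline\Psi$ to all
smaller ranks vanish. In that case
$\|u\|^2=\int_{[G]}\theta(\overline u,\varphi)\overline\Psi\,dg=0$. Since $\Psi$
is orthogonal to the constants, we obtain $u=0$ first for $r=1$ and then for
$r=2$. Thus $\Psi$ is of kind (d).

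Finally, for $r=1$ we have $\theta(\Xi,\varphi)=\theta_\eta$, where $\eta$ is the
integral of $\Xi(s)\omega(s)\varphi$ over a fundamental domain contained in a
Siegel set. This integral converges in $\cS(V(\A))$ because $\Xi$ decreases
rapidly. So $\theta(\Xi,\varphi)$ is a sum of functions of kinds (a) and (b).
\end{proof}

The following two estimates are proved in Section~\ref{s:estimates}. Recall that
$M_f(T)$ is defined by \eqref{e:M}.

\begin{proposition}\label{p:two}
Let $\Psi$ be of kind {\rm(c)}. For smooth $f\in\cT$ with $\|f\|=1$ we have
\[
\int_{[G]}|f|^2\,\Psi\,dg\ll_\Psi\|\cD^{-1}f\|^{1/5}.
\]
\end{proposition}

\begin{proposition}\label{p:period}
Let $f\in\cT$ be smooth with $\|f\|=1$. Put $\varepsilon=\|\cD^{-1}f\|$, and let
$T\ge1$.
\begin{enumerate}
\item We have $M_f(T)\ll T^2$.
\item If $T\le\varepsilon^{-1/7}$, then $M_f(T)\ll\log2T$.
\item Suppose that $f$ is a Hecke eigenfunction outside $\Sigma$, that
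$|\Sigma|\le\varepsilon^{-1/56}$ and that $T\le\varepsilon^{-1/14}$. Then
$M_f(T)\ll T^{1/2}\varepsilon^{1/14}\log^3(2/\varepsilon)$.
\end{enumerate}
\end{proposition}

\begin{proof}[Proof of Theorem~\ref{t:main}]
By \eqref{e:decay} and the Cauchy--Schwarz inequality,
\begin{equation}\label{e:dyadic}
\int_{F^\times\backslash\Omega}|f_1^\natural f_2^\natural f_3^\natural|\,dy
\ll_{\varphi}\sum_{T=1,2,4,\dots}T^{2-m/2}M_{f_1}(T)^{1/2}M_{f_2}(T)^{1/2}.
\end{equation}
This is $O(\|f_1\|\|f_2\|)$ by Proposition~\ref{p:period}(1). Thus both sides of
\eqref{e:triple} are continuous in $f_1$ and $f_2$ for the $L^2$-norm, and (1)
follows from Lemma~\ref{l:triple}.

We turn to (2), with $\varepsilon=\|\cD^{-1}f\|\le1$. If
$|\Sigma|>\varepsilon^{-1/56}$, then $(1+|\Sigma|)^4\varepsilon^{1/15}\ge1$ and
the assertion is trivial. Otherwise we treat the four kinds of $\Psi$ in
Lemma~\ref{l:decomp} separately. Kind (a) is clear, and $\int\Psi=0$ for the
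other kinds.

For kind (d), the function $|f|^2$ is an $L^1$-limit of functions
$\theta_\varphi\overline{\theta_\varphi}=\theta_{\varphi\otimes\overline\varphi}$,
so that $\int|f|^2\Psi=0$. Kind (c) is Proposition~\ref{p:two}. For kind (b) we
apply \eqref{e:triple} and \eqref{e:dyadic} to $f$, $\overline f$ and $\Psi$. As
$2-m/2\le-9/2$, Proposition~\ref{p:period} gives
\[
\int_{[G]}|f|^2\Psi\,dg\ll
\varepsilon^{1/14}\log^3(2/\varepsilon)\sum_{T\le\varepsilon^{-1/14}}T^{-4}
+\sum_{T>\varepsilon^{-1/14}}T^{-5/2}\ll\varepsilon^{1/15},
\]
where $T$ runs over powers of $2$.
\end{proof}

\section{Proof of the two estimates}\label{s:estimates}

\subsection{Specification of norms}
Both estimates rest on one bound for the oscillating kernel $\psi(t(y,z))$.

Fix a lattice $\Lambda=\mathfrak n\prod_{v<\infty}L_v$, where the ideal
$\mathfrak n$ is so divisible that $\psi$ is trivial on
$\widehat{\mathcal O}\,q(\Lambda)$. Let $\Lambda^\vee$ be its dual with respect
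to $\psi((\ ,\ ))$. Call an idele $t$ \emph{large} if $|t_v|_v\ge1$ for every
$v$. For any idele $t$, let $t^+$ be the large idele obtained by replacing the
components with $|t_v|_v<1$ by $1$, and put $t^-=t/t^+$.

\begin{Definition}
For a large idele $t$, let $\cS_t$ be the space of $\varphi\in\cS(V(\A))$ which
are supported in $V(F_\infty)\times\Lambda^\vee$ and are invariant under
translation by $t^{-1}\Lambda$. Put
\[
\|\varphi\|_t^2=\sum_D\|D\varphi\|^2_{L^2(V(\A))}.
\]
Here $D=\prod_{v\mid\infty}D_v$, and $D_v$ runs over the words of length at most
$2m$ in the real coordinates of $V(F_v)$ and in the corresponding partial
derivatives, each derivative being divided by the ordinary modulus of $t_v$.
\end{Definition}

We call a family of functions $a\in\cS(V(\A)^2)$ \emph{bounded} if its members
lie in $\cS_1$ in each variable and have bounded Schwartz seminorms.

\begin{lemma}\label{l:kernel}
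Let $a$ vary in a bounded family, let $t$ be any idele, and put
\[
\Phi(y,z)=a(y,z)\,\psi\bigl(t(y,z)\bigr).
\]
Let $\lambda_1,\lambda_2$ be tempered distributions such that
$|\lambda_i(\varphi)|\le C_i\|\varphi\|_{t^+}$ on $\cS_{t^+}$. Then
\begin{align}
(\lambda_1\otimes\lambda_2)(\Phi)&\ll C_1C_2\,|t^+|^{-m/2},\label{e:k1}\\
\bigl((\lambda_1\circ\cD)\otimes\lambda_2\bigr)(\Phi)
&\ll C_1C_2\,|t^+|^{2-m/2}.\label{e:k2}
\end{align}
\end{lemma}

\begin{proof}
The adele $t-t^+$ is integral at the finite places and bounded at the infinite
ones. So we may absorb $\psi((t-t^+)(y,z))$ into $a$ and assume that $t=t^+$.
Then $\Phi$ lies in $\cS_t$ in each variable. By the Riesz representation
theorem, on $\cS_t$ we have
\[
\lambda_i(\varphi)=\sum_D[D\varphi,h_{i,D}]
\qquad\text{with}\qquad\sum_D\|h_{i,D}\|_{L^2}^2\le C_i^2 .
\]
Each $(D\otimes D')\Phi$ has the same shape as $\Phi$, with $a$ in another
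bounded family. For \eqref{e:k1} it is therefore enough to show that the operator
on $L^2(V(\A))$ with kernel $\Phi$ has norm $O(|t|^{-m/2})$. The kernel
$\psi(t(y,z))$ defines $|t|^{-m/2}$ times a unitary operator. By Fourier
inversion, $a$ is an integral of products of a character of $y$ and a character
of $z$, against a measure of bounded total mass. This proves \eqref{e:k1}.

Applying $\Delta$ in the variable $y$ replaces $a$ by $|t_\infty|^2$ times a
member of a bounded family. The space $\cS_t$ is stable under $\prod_vK_v$, and it
is fixed pointwise by a principal congruence subgroup whose level has norm
$O(|t_f|)$. So $\cN$ has norm $O(|t_f|)$ on $\cS_t$. Now \eqref{e:k2} follows
from \eqref{e:k1}.
\end{proof}

\subsection{Proof of Proposition~\ref{p:two}}
\subsubsection{Norms of theta series}
Fix a compact neighborhood
$\mathcal U=\mathcal U_\infty\times\SL_2(\widehat{\mathcal O})$ of $1$ in
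$\SL_2(\A)$. For $g\in\mathrm{GL}_2(\A)$ put
\[
\mu(g)=\#\bigl(g^{-1}\Gamma g\cap\mathcal U\mathcal U^{-1}\bigr).
\]
We claim that
\begin{equation}\label{e:mu}
\sup_{\delta\in\mathrm{GL}_2(\A)}\int_{[\SL_2]}\mu(s\delta)^{1/2}\,ds<\infty .
\end{equation}
Indeed, $\mu$ is invariant under the center and under left translation by
$\mathrm{GL}_2(F)$. Since $\A^\times/F^\times(\A^\times)^2$ is compact, a change
of the variable $s$ lets us restrict $\delta$ to a compact set. On a Siegel set
with diagonal part $\mathrm{diag}(a,a^{-1})$ we then have
$\mu(s\delta)\ll|a|^2$, while the measure is $|a|^{-2}d^\times a$. This gives
\eqref{e:mu}.

\begin{lemma}\label{l:norm}
Let $t$ be a large idele with positive archimedean components, and put
$\delta=\mathrm{diag}(t,1)$. For $\eta>0$, $\varphi\in\cS_t$ and
$s\in\Mp_1(\A)$ we have
\[
\|\theta^0_{\omega(s)\varphi}\|^2\ll_\eta\mu(s\delta)\,|t|^{2+\eta}\,\|\varphi\|_t^2 .
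\]
\end{lemma}

\begin{proof}
Let $\mathcal K_v$ be the conjugate by $\delta_v$ of the standard maximal compact
subgroup of $\SL_2(F_v)$. At a finite place it is generated by the upper
unipotent matrices with entry in $t_v\mathcal O_v$ and the lower unipotent
matrices with entry in $t_v^{-1}\mathcal O_v$. The former preserve the local
factor of $\cS_t$ by inspection. So do the latter, as one sees after a Fourier
transform. At an infinite place, $\mathcal K_v$ acts by bounded matrices on the
span of the coordinates and the scaled derivatives. Hence it changes the local
norm by a bounded factor.

Write $s_v\in\mathcal K_v\,\mathrm{diag}(a_v,a_v^{-1})\,\mathcal K_v$ with
$|a_v|_v\ge1$. For local vectors $\varphi_v$ and $\varphi'_v$ we have
\[
\bigl|[\omega(\mathrm{diag}(a_v,a_v^{-1}))\varphi_v,\overline{\varphi'_v}]\bigr|
\le|a_v|_v^{-m/2}\|\varphi_v\|_{L^1}\|\varphi'_v\|_{L^\infty}
\ll\Bigl(\frac{|t_v|_v}{|a_v|_v}\Bigr)^{m/2}\|\varphi_v\|_t\|\varphi'_v\|_t .
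\]
The second inequality comes from the support and invariance conditions at a
finite place, and from Sobolev's inequality at an infinite place. Its constant is
$1$ outside a fixed finite set of places. We also have the trivial bound given by
unitarity. Norms of sesquilinear forms multiply under tensor products of Hilbert
spaces. Therefore
\[
|[\omega(s)\varphi,\overline\varphi]|\ll\rho(\delta^{-1}s\delta)\|\varphi\|_t^2,
\qquad
\rho(s)=\prod_v\min\Bigl(1,\frac{|t_v|_v}{\|s_v\|_v}\Bigr)^{m/2}.
\]

The ball $\|s_v\|_v\le R$ in $\SL_2(F_v)$ has volume $O(R^2)$. So the integral of
the local factor of $\rho$ is $O(|t_v|_v^2)$. At a finite place with $|t_v|_v=1$
it is $1+O(N_v^{2-m/2})$, if $\SL_2(\mathcal O_v)$ has volume one. Hence
$\int_{\SL_2(\A)}\rho\ll|t|^{2+\eta}$.

Put $g=s\delta$. By \eqref{e:rallis1},
\[
\|\theta^0_{\omega(s)\varphi}\|^2\ll\|\varphi\|_t^2\sum_{\gamma\in\Gamma}\rho(g^{-1}\gamma g).
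\]
The function $\rho$ changes by a bounded factor under right translation by
$\mathcal U$, and the sets $g^{-1}\gamma g\,\mathcal U$ overlap with multiplicity
at most $\mu(g)$. So the last sum is $O(\mu(g)\int\rho)$.
\end{proof}

\subsubsection{Polar decomposition}
Let $H=\SL_2\times\SL_2\subset\Sp_2$. Let $n(t)\in\Sp_2(\A)$ be the unipotent
element which acts on $\cS(V(\A)^2)$ by multiplication by $\psi(t(y,z))$. Let
$\mathfrak T$ be the set of large ideles whose components are powers of
$\varpi_v^{-1}$ at the finite places and powers of $2$ at the infinite ones. Then
$\sum_{t\in\mathfrak T}|t|^{-\sigma}<\infty$ for $\sigma>1$.

\begin{lemma}\label{l:polar}
There is a compact set $C\subset\Sp_2(\A)$ such that
\[
\Sp_2(\A)=\bigcup_{t\in\mathfrak T}H(\A)\,n(t)\,C .
\]
The image of $n(t)C$ in $H(\A)\backslash\Sp_2(\A)$ has volume
$O_\eta(|t|^{3+\eta})$ for every $\eta>0$.
\end{lemma}

\begin{proof}
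View $\Sp_2$ as the spin group of a split quadratic form $Q$ in five variables.
Then $H$ is the stabilizer of a vector $u_0$ with $Q(u_0)=1$, and
$u_0n(t)=u_0+te$ for a non-zero isotropic vector $e$. Let $u$ be an $F_v$-point
of the quadric $Q=1$. Choose a component $t_v$ as above with
$|t_v|_v\asymp\|u\|_v$, and with equality at almost all places. Then $u/t_v$ and
$u_0/t_v+e$ have size $\asymp1$, and $Q$ takes the value $t_v^{-2}$ on both.

At almost all places both vectors are primitive, so they are conjugate under
$\Sp_2(\mathcal O_v)$. At each remaining place, $\Sp_2(F_v)$ acts transitively
and submersively on the non-zero vectors on which $Q$ takes a given square value,
zero included. By compactness, the two vectors are conjugate under a fixed
compact set. This proves the first assertion.

The part of the quadric where $\|u\|_v\le R$ has invariant measure $O(R^3)$ for
$R\ge1$. For $R=1$ it has measure $1+O(N_v^{-2})$ at almost all places. The
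second assertion follows.
\end{proof}

\subsubsection{Completion of the proof}
Let $\Psi=\theta(\Xi,\varphi_0)$. For $f\in\cT$ define a tempered distribution by
\[
\lambda_f(\varphi)=\int_{[G]}\theta_\varphi f\,dg=\int_{[G]}\theta^0_\varphi f\,dg .
\]
Suppose first that $f_i=\theta^0_{\varphi_i}$ for $i=1,2$. By \eqref{e:rallis1},
\[
\sum_{\gamma\in H(F)}[\omega(\gamma)\Phi,\varphi_1\otimes\varphi_2]
=(\lambda_{f_1}\otimes\lambda_{f_2})(\Phi)
\]
when $\Phi$ is a pure tensor, and so for all $\Phi\in\cS(V(\A)^2)$ by continuity.
Since $\Psi$ is orthogonal to $\cT_1$, we have
$\int f_1f_2\Psi=\int\theta_{\varphi_1\otimes\varphi_2}\Psi$. Hence
\eqref{e:rallis2} gives
\begin{equation}\label{e:smoothing}
\int_{[G]}f_1f_2\Psi\,dg=\int_{H(F)\backslash\Sp_2(\A)}
\Xi(s)\,(\lambda_{f_1}\otimes\lambda_{f_2})\bigl(\omega(s)\varphi_0\bigr)\,ds .
\end{equation}

Write $s=(s_1,s_2)n(t)c$ as in Lemma~\ref{l:polar}, and choose $\Lambda$ so that
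the functions $\omega(c)\varphi_0$ form a bounded family. For arbitrary
$f_i\in\cT$, Lemma~\ref{l:norm} bounds the norm of
$\lambda_{f_i}\circ\omega(s_i)$ on $\cS_t$ by
$O(\mu(s_i\delta)^{1/2}|t|^{1+\eta}\|f_i\|)$. The cusp form $\Xi$ is bounded. So
by \eqref{e:k1} and \eqref{e:mu}, the part of the integral \eqref{e:smoothing}
which belongs to $t$ converges absolutely and is
\begin{equation}\label{e:piece}
\ll|t|^{3+\eta}\cdot|t|^{2+2\eta}\cdot|t|^{-m/2}\,\|f_1\|\|f_2\|
\le|t|^{-3/2+3\eta}\,\|f_1\|\|f_2\| .
\end{equation}
Take $\eta=1/100$. Then \eqref{e:piece} is summable over $\mathfrak T$, and
\eqref{e:smoothing} extends by continuity to all $f_1,f_2\in\cT$.

Now let $f_1=f$ and $f_2=\overline f$. Put $f'=\cD^{-1}f$ and
$\varepsilon=\|f'\|$. We have $\lambda_f=\lambda_{f'}\circ\cD$, and $\cD$
commutes with $\omega(s_1)$. Using \eqref{e:k2} in place of \eqref{e:k1}, we may
replace $\|f_1\|$ in \eqref{e:piece} by $|t|^2\varepsilon$. Since
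$\min(1,|t|^2\varepsilon)\le|t|^{2/5}\varepsilon^{1/5}$, we obtain
\[
\int_{[G]}|f|^2\Psi\,dg\ll\varepsilon^{1/5}\sum_{t\in\mathfrak T}|t|^{-11/10+3\eta}
\ll\varepsilon^{1/5}.
\]
This proves Proposition~\ref{p:two}.

\subsection{A Bessel inequality for orthogonal periods}
Here we prove (1) and (2) of Proposition~\ref{p:period}.

\subsubsection{Shells}
For $T\ge1$, let $\tau$ be the idele with $|\tau|=T$ whose finite components are
$1$ and whose archimedean components are equal and positive. Fix a large constant
$C_0$. Let $\chi_f$ be the characteristic function of the set of $y\in V(\A_f)$
such that $\|y_v\|_v=1$ for $v\notin S$ and $C_0^{-1}\le\|y_v\|_v\le C_0$ for
finite $v\in S$. Let $0\le\chi_0\le1$ be a smooth function with compact support in
$\prod_{v\mid\infty}(V(F_v)\setminus\{0\})$, equal to $1$ where
$C_0^{-1}\le\|y_v\|_v\le C_0$ for all $v\mid\infty$. Put
\[
\chi(y)=\chi_0(y_\infty/\tau)\,\chi_f(y_f),\qquad
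B_T=\{y\in\Omega:\ y_\infty/\tau\in\operatorname{supp}\chi_0,\ \chi_f(y_f)=1\}.
\]
By the choice of $S$ and the $S$-unit theorem, if $C_0$ is large enough then every
$F^\times$-orbit with $T/2<\|y\|\le T$ meets the set where $\chi=1$. For $T=1$ the
same is true of every orbit with $\|y\|\le1$. Every orbit meets $B_T$ in $O(1)$
points.

Fix $\beta\in\cS(V(\A))$ which equals $1$ on $\tau^{-1}B_T$ for all $T$, and
choose $\Lambda$ so that $\beta\in\cS_1$. For $\xi\in L^2(B_T)$ put
\[
\nu_\xi(\varphi)=\int_{B_T}\xi(y)\,\varphi(y/\tau)\,dy .
\]

\begin{lemma}\label{l:trace}
Let $c\in F^\times$ and $t=c\tau^2$. For $\varphi\in\cS_{t^+}$ we have
\[
|\nu_\xi(\varphi)|\ll T^{m/2}\,|t^-|^{-1/2}\,\|\xi\|\,\|\varphi\|_{t^+}.
\]
\end{lemma}

\begin{proof}
Tile $V(\A)$ by translates of the cell $(\tau/t^+)(I\times\Lambda)$, where $I$ is
a unit cube in $V(F_\infty)$. The cells have volume $\asymp T^m|t^+|^{-m}$.

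On the intersection of a cell with $B_T$, the values of $q$ lie in a translate of
$\tau^2/t^+$ times a fixed compact subset of $\A$. As
$|\tau^2/t^+|=|t^-|\le1$, only $O(1)$ elements $d\in F$ occur. For each of them,
the measure of the intersection with $\Omega_d$ is at most a product of local
measures. The local measure is bounded by a constant times the volume of the
local cell divided by $|\tau_v^2/t^+_v|_v$. The constants are as follows.
\begin{itemize}
\item For $v\in S$ the constant is bounded, because $dq$ does not vanish on a
compact set which avoids the origin.
\item For $v\notin S$ with $|t^+_v|_v>1$ it equals $1$, by Hensel's lemma,
because the vectors are primitive.
\item For $v\notin S$ with $|t_v^+|_v=1$ it is $1+O(N_v^{1-m/2})$, by counting
points modulo $\varpi_v$.
\end{itemize}
So each cell meets $B_T$ in a set of measure $O(T^m|t^+|^{-m}|t^-|^{-1})$.

On a cell, $\varphi(y/\tau)$ does not depend on $y_f$. By Sobolev's inequality,
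the square of its maximum is $O(|t^+|^m)$ times the integral of
$\sum_D|D\varphi|^2$ over the cell scaled by $\tau^{-1}$. Summing over the cells
gives
\[
\int_{B_T}|\varphi(y/\tau)|^2\,dy\ll T^m|t^-|^{-1}\|\varphi\|_{t^+}^2 .
\]
The lemma follows by the Cauchy--Schwarz inequality.
\end{proof}

\subsubsection{The inequality}
Put $\xi=\chi f^\natural$ and $M=\int_\Omega\chi|f^\natural|^2\,dy$, so that
$\|\xi\|^2\le M$. The function $\xi$ is smooth and compactly supported, and it
lives on finitely many of the smooth closed subvarieties $\Omega_d$. As $F$ is
discrete in $\A$, it is the restriction to $\Omega$ of some
$\varphi\in\cS(V(\A))$. By \eqref{e:unfold} we have
$M=\int\theta^0_\varphi\overline f\le\|\theta^0_\varphi\|$. Using
\eqref{e:unfold} again, together with \eqref{e:period}, we obtain
\[
M^2\le\|\theta^0_\varphi\|^2
=\sum_{c\in F^\times}\int_\Omega\xi(cy)\overline{\xi(y)}\,dy+\sum_{c\in F^\times}J_c,
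\]
where, with $t=c\tau^2$,
\[
J_c=\int_\Omega\!\int_\Omega\xi(y)\overline{\xi(z)}\,\psi\bigl(c(y,z)\bigr)\,dy\,dz
=(\nu_\xi\otimes\nu_{\overline\xi})\bigl(\beta(y)\beta(z)\psi(t(y,z))\bigr).
\]
The first sum is $O(M)$, because orbits meet $B_T$ in $O(1)$ points. Note that
$|t^+||t^-|=T^2$. So \eqref{e:k1} and Lemma~\ref{l:trace} give
\[
J_c\ll T^m|t^-|^{-1}|t^+|^{-m/2}M=|t^-|^{m/2-1}M .
\]
We have $|t^-|=\prod_v\max(1,|c^{-1}/\tau_v^2|_v)^{-1}$. Hence
Lemma~\ref{l:count} shows that
\begin{equation}\label{e:csum}
\sum_{c\in F^\times}|t^-|^\sigma\ll T^2\qquad(\sigma>2).
\end{equation}
It follows that $M^2\ll T^2M$, i.e. $M\ll T^2$. Summing over dyadic ranges of the
height proves (1).

For (2), let $f'=\cD^{-1}f$ and let $\xi'$ be the restriction of
$(f')^\natural$ to $B_T$. By (1) we have $\|\xi'\|\ll T\varepsilon$. The measure
on $\Omega$ is $G(\A)$-invariant, and $\chi_f$ is invariant under $\prod_vK_v$.
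So we may transfer $\cD$ from $f^\natural=\cD(f')^\natural$ to the test function.
This gives
\[
\nu_\xi(\phi)=\nu_{\xi'}\bigl(\cD(\chi_0\phi)\bigr)\qquad(\phi\in\cS(V(\A))).
\]
Now apply \eqref{e:k2} with $a=\chi_0(y_\infty)\beta(y)\beta(z)$. We get
\[
J_c\ll|t^+|^2\,|t^-|^{m/2-1}\,\|\xi'\|\|\xi\|
\ll T^5\varepsilon\,|t^-|^{m/2-3}M^{1/2}.
\]
Since $m/2-3>2$, the bound \eqref{e:csum} yields
\[
M^2\ll M+T^7\varepsilon M^{1/2}.
\]
Therefore $M\ll1$ when $T\le\varepsilon^{-1/7}$. Summing over dyadic ranges proves
(2).

\subsection{Amplification}
It remains to prove Proposition~\ref{p:period}(3). The local input is a form of
the familiar fact, used by Iwaniec and Sarnak~\cite{IS}, that the Hecke
eigenvalues at $p$ and $p^2$ cannot both be small.

For $v\notin S$ and $y\in\Omega$, define an integer $e_v(y)\ge0$ by
\[
N_v^{e_v(y)}=\|y_v\|_v^2/|q(y)|_v .
\]
It is the valuation of $q$ at a primitive vector of $L_v$ on the line $F_vy_v$,
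and it is invariant under $F^\times$. The product formula gives
$\prod_{v\notin S}N_v^{e_v(y)}\ll\|y\|^2$. Hence
\begin{equation}\label{e:few}
\#\{v\notin S:e_v(y)>0\}\ll\log(2+\|y\|).
\end{equation}

\begin{lemma}\label{l:hecke}
Let $v\notin S$, and let $f$ be a smooth $K_v$-invariant eigenfunction of $T_v$.
Then
\[
\int_{\|y\|\le T,\ e_v(y)=0}|f^\natural|^2\,dy\ \ll
\int_{\|y\|\le TN_v^2,\ e_v(y)\in\{2,4\}}|f^\natural|^2\,dy ,
\]
where the integrals are taken in $F^\times\backslash\Omega$. The implied constant
does not depend on $v$, $f$ or $T$.
\end{lemma}

\begin{proof}
Write $N=N_v$. The quotient $F^\times\backslash\Omega$ is the disjoint union of
the spaces $\{\pm1\}\backslash\Omega_d$, with $d$ running modulo squares. So we
may work on one $\Omega_d$ with $d$ of even valuation at $v$, and fix the
components of $y$ away from $v$.

By Witt's theorem over $\mathcal O_v$, the vectors $y_v$ with $q(y_v)=d$ and
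$e_v=2j$ form a single $K_v$-orbit. Let $\phi_j$ be the value of $f^\natural$ on
it. On this orbit $\|y_v\|_v=|d|_v^{1/2}N^j$, and its measure is
$\asymp(|d|_v^{1/2}N^j)^{m-2}$. Put $b_j=N^{j(m/2-1)}\phi_j$. It suffices to prove
that
\begin{equation}\label{e:b}
|b_0|\ll|b_1|+|b_2| .
\end{equation}

The value $(T_vf)^\natural(y)$ is the sum of $\phi_{j'}$ over the neighbors $L'$,
where $2j'$ is the invariant $e_v$ of $y_v$ computed with $L'$ in place of $L_v$.
The neighbors correspond bijectively to the isotropic lines $\ell$ in
$L_v/\varpi_vL_v$, and $L_v\cap L'$ is the preimage of $\ell^\perp$. Let $x$ be a
primitive vector of $L_v$ on $F_vy_v$, and let $\bar x$ be its reduction. There
are three cases.
\begin{itemize}
\item If $\ell$ is not orthogonal to $\bar x$, then $\varpi_vx$ is primitive in
$L'$, and $j'=j+1$.
\item If $\ell$ contains $\bar x$, which requires $j\ge1$, then $x/\varpi_v$ is
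primitive in $L'$, and $j'=j-1$.
\item Otherwise $x$ is primitive in $L'$, and $j'=j$.
\end{itemize}
A non-degenerate quadratic space of dimension $n$ over the residue field has
$(N^{n-1}-1)/(N-1)+O(N^{n/2-1})$ isotropic lines. So for $j=0$ the first case
occurs
\[
B=N^{m-2}+O(N^{m/2-1})
\]
times. For $j\ge1$ the vector $\bar x$ is isotropic, and the first case occurs
exactly $N^{m-2}$ times. Let $\alpha$ be the eigenvalue of $T_v$ minus the number
of neighbors. Then
\[
\alpha\phi_0=B(\phi_1-\phi_0),\qquad
\alpha\phi_1=(\phi_0-\phi_1)+N^{m-2}(\phi_2-\phi_1).
\]
Eliminating $\alpha$, we find
\[
\phi_0^2=B\phi_1^2+(N^{m-2}+1-B)\phi_0\phi_1-N^{m-2}\phi_0\phi_2 .
\]
Thus $|b_0|^2\ll|b_1|^2+|b_0||b_1|+|b_0||b_2|$, and \eqref{e:b} follows.
\end{proof}

Now let $f$, $\Sigma$ and $T$ be as in Proposition~\ref{p:period}(3). By (1) we
may assume that $\varepsilon$ is small. Define $Y$ by $TY^2=\varepsilon^{-1/7}$,
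so that $Y\ge\varepsilon^{-1/28}$ and $|\Sigma|\le Y^{1/2}$. By the prime ideal
theorem, there are $\gg Y/\log Y$ places $v\notin S\cup\Sigma$ with $N_v\le Y$.

Sum the inequality of Lemma~\ref{l:hecke} over these places. By \eqref{e:few},
each $y$ with $\|y\|\le T$ is counted $\gg Y/\log Y$ times on the left, and each
$y$ is counted $O(\log(1/\varepsilon))$ times on the right. Using (2), we obtain
\[
\frac{Y}{\log Y}\,M_f(T)\ll\log(1/\varepsilon)\,M_f(\varepsilon^{-1/7})
\ll\log^2(1/\varepsilon).
\]
Since $Y^{-1}=T^{1/2}\varepsilon^{1/14}$, this is (3). The proofs of
Proposition~\ref{p:period} and of Theorem~\ref{t:main} are now complete.

\section{Proof of Corollary~\ref{c:main}}\label{s:cor}

For each $R$, the spectral subspace of $L^2([G])$ on which $\cN\le R$ is fixed by
a single open compact subgroup $K$ of $G(\A_f)$. The operator $\Delta$ is
elliptic on the compact manifold $[G]/K$. Hence $\cD^{-1}$ is a norm limit of
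compact operators, and so it is compact. As $f_j\to0$ weakly, we have
$\|\cD^{-1}f_j\|\to0$. By \eqref{e:main},
\[
\int_{[G]}|f_j|^2\,\Psi\,dg\longrightarrow\int_{[G]}\Psi\,dg
\]
for every automorphic form $\Psi$. Since $[G]$ is compact, the automorphic forms
are dense in $C([G])$ for the uniform norm. The measures $|f_j|^2dg$ have total
mass one, so the convergence holds for every continuous $\Psi$. \qed

\end{document}
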